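\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbR}{{\mathbf R}}
\newcommand{\bbZ}{{\mathbf Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\hRW}{h_{\rm RW}}
\DeclareMathOperator{\Bnd}{Bnd}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PA}{PA}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

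\title[Minimal quotients of Poisson boundaries]{Minimal quotients of Poisson boundaries\\ at every entropy level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\mu$-boundary of a group is an equivariant quotient of the Poisson boundary of the $\mu$-random walk. Its Furstenberg entropy lies between zero and the entropy of the walk.

We consider non-abelian free groups and surface groups, with any generating measure of finite entropy and finite logarithmic moment. We show that every intermediate value is the entropy of continuum many essentially free $\mu$-boundaries that have no non-trivial proper quotients. Dodds and Furman proved this for sufficiently small values, assuming a finite exponential moment and, for free groups, rank at least three.

The boundaries are generic limits of piecewise affine actions whose image contains Thompson's group $V$.
\end{abstract}

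\maketitle

\section{Introduction and statement of the main results}

Consider a random walk on a countable group $\Gamma$ whose step distribution $\mu$ has finite Shannon entropy and is \emph{generating}, meaning that every element of $\Gamma$ is a product of elements of its support. The measurable equivariant quotients of the Poisson boundary $(B,\nu)$ are called \emph{$\mu$-boundaries}. They form a lattice, denoted $\Bnd(\Gamma,\mu)$. The Furstenberg entropy
\[
 h_\mu(Y,\eta)=\sum_{g\in\Gamma}\mu(g)\int_Y-\log\frac{\dd g^{-1}\eta}{\dd\eta}\dd\eta
\]
of a $\mu$-stationary space is at most the Avez entropy $\hRW(\Gamma,\mu)=\inf_n\frac1nH(\mu^{*n})$. On $\Bnd(\Gamma,\mu)$ it increases strictly, from $0$ at the one-point space to $\hRW(\Gamma,\mu)$ at $B$; see \cite{KV,Furman}. A non-trivial $\mu$-boundary is \emph{minimal}, or \emph{prime}, if its only quotients are itself and the point.

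\medskip

For free groups, the entropies of general ergodic stationary spaces are well understood. Bowen \cite{Bowen} proved that they fill $[0,\hRW]$ for the simple random walk. This was extended to finitely supported measures by Hartman and Yadin \cite{HY}, and to measures of finite entropy and finite logarithmic moment by Brieussel and Zheng \cite{BZ}; see also \cite{BO}. The spaces in these works are Poisson bundles over invariant random subgroups. They have non-trivial measure-preserving quotients, and so are not $\mu$-boundaries.

Less is known about boundaries. For free groups and measures with a finite first moment, Hartman and Tamuz \cite{HT} obtained arbitrarily small positive values of the entropy, and Tamuz and Zheng \cite{TZ} obtained a Cantor set of values. Dodds \cite{Dodds} studied larger values for the simple random walk, and suggested that all of $[0,\hRW]$ should occur. Bj\"orklund, Hartman and Oppelmayer \cite{BHO1} found prime Poisson boundaries, and an interval of boundary entropies, for specially constructed measures on other groups.

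The closest result to ours is the main theorem of Dodds and Furman \cite{DF}. It concerns free groups of rank at least three and surface groups, with a generating measure of finite exponential moment. It provides a constant $h_1>0$ such that each $t\in(0,h_1)$ is the entropy of continuum many essentially free minimal boundaries. These come from small deformations of compact representations in ${\rm PSL}_2(\mathbf C)$, and the method is limited to low entropy. The following question remains.

\begin{problem}
Which numbers in $[0,\hRW(\Gamma,\mu)]$ are entropies of $\mu$-boundaries, and which are entropies of minimal ones?
\end{problem}

The answer depends on the group.

\begin{example}
If $\Gamma$ has property (T), then no sufficiently small positive number occurs \cite{Nevo}. If $\Gamma$ is a lattice in a higher rank simple Lie group and $\mu$ is a Furstenberg measure, then $\Bnd(\Gamma,\mu)$ is finite, by the Factor Theorem of Margulis \cite{Margulis}.
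\end{example}

\subsection{Main results}

We solve the problem for free groups and surface groups. Recall that $\mu$ has a \emph{finite logarithmic moment} if $\sum\mu(g)\log(1+|g|)<\infty$, where $|g|$ is a word length.

\begin{mthm}\label{T:main}
Let $\Gamma$ be a free group of finite rank at least $2$, or the fundamental group of a closed orientable surface of genus at least $2$. Let $\mu$ be a generating probability measure on $\Gamma$ with finite entropy and finite logarithmic moment. Then for every
\[
 0<t<\hRW(\Gamma,\mu)
\]
there are distinct $\mu$-boundaries $B_{s,t}$, $s\in[0,1]$, with the following properties.
\begin{itemize}
\item $h_\mu(B_{s,t})=t$.
\item $\Gamma$ acts essentially freely on $B_{s,t}$.
\item $B_{s,t}$ is minimal. More strongly, $L^1_0(B_{s,t})$ has no non-zero proper closed $\Gamma$-invariant subspace.
\end{itemize}
\end{mthm}

Here $L^1_0$ is the space of absolutely continuous signed measures of total mass zero, on which $\Gamma$ acts by push-forward.

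The range of $t$ is optimal, since the values $0$ and $\hRW(\Gamma,\mu)$ are attained only by the point and by the Poisson boundary. Besides removing the restriction $t<h_1$ from the theorem of \cite{DF}, Theorem~\ref{T:main} weakens the moment assumption and includes the free group of rank two. We do not address the second theorem of \cite{DF}, on cubes in $\Bnd(\Gamma,\mu)$. We note, however, that the identity
\[
 h_\mu(Y)+h_\mu(Y')=h_\mu(Y\vee Y')+h_\mu(Y\wedge Y'),
\]
which holds in those cubes, fails for any two distinct minimal boundaries of entropy greater than $\hRW(\Gamma,\mu)/2$.

Apart from freeness, the result extends to \emph{limit groups}, that is, to finitely generated fully residually free groups.

\begin{mcor}\label{C:limit}
Let $\Gamma$ be a non-abelian limit group and $\mu$ a generating probability measure with finite entropy and finite logarithmic moment. Then
\[
 h_\mu\bigl(\Bnd(\Gamma,\mu)\bigr)=[0,\hRW(\Gamma,\mu)],
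\]
and every interior value is attained by continuum many minimal boundaries.
\end{mcor}

\subsection{Our approach}

We let $\Gamma$ act on a finite union of intervals by piecewise affine bijections, and call the action \emph{full} if its image contains Thompson's group $V$. A full action has a unique stationary measure, and defines a $\mu$-boundary (Section~\ref{S:stationary}). Elements of $V$ can be cut and pasted. This makes the boundary minimal even if the measure is singular, so we do not need the absolute continuity on which \cite{DF} relies.

As in \cite{Bowen,DF}, a prescribed entropy is reached by the Intermediate Value Theorem. Moving the discontinuities of the maps gives continuous paths of boundaries (Section~\ref{S:continuity}), and such a path can cover almost the whole range of entropy (Section~\ref{S:range}).

Full actions are far from free. To correct this, we take the product with a finite $\Gamma$-set, and then modify it on a small set so that it is full again (Section~\ref{S:perturbation}). The new boundary is close to the old one, while a chosen element of $\Gamma$ now has few fixed points. This can be done along a whole path at once. A Baire category argument in a space of paths then gives Theorem~\ref{T:main} (Section~\ref{S:proof}). Category methods for stationary actions were used earlier by Bowen, Hartman and Tamuz \cite{BHT}.

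\section{Notation and preliminary facts}

Throughout, $\Gamma$ has a finite symmetric generating set $S$, and $\mu$ is generating, with finite entropy and finite logarithmic moment. Stationary measures are probability measures, and functions are real valued.

\subsection{Random walks and entropy}

Let $\omega=(g_1,g_2,\dots)$ be a sequence of independent elements of law $\mu$. Write $w_n=g_1\cdots g_n$, and let $T$ be the shift. The moment assumption gives $\log(1+|g_1|+\dots+|g_n|)=o(n)$ almost surely. So we can fix integers $R_n\ge n$ with
\begin{equation}\label{e:Rn}
 \log R_n=o(n),\qquad \bbP(|w_n|>R_n)\to0.
\end{equation}
Since $\mu$ is generating, every stationary measure $\eta$ satisfies
\begin{equation}\label{e:harnack}
 g\eta\le C_g\,\eta,
\end{equation}
where $C_g$ depends only on $g$ and $\mu$.

Let $z$ have law $\eta$ and be independent of $\omega$. Then $nh_\mu(\eta)=h_{\mu^{*n}}(\eta)$ is the mutual information of $w_n$ and $w_nz$. Hence
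\begin{equation}\label{e:entropy}
 nh_\mu(\eta)=H(w_n)-H(w_n\mid w_nz)=H(w_nz\mid z)-H(z\mid w_nz).
\end{equation}
The second equality follows by subtracting $H(w_n\mid z,w_nz)$ from both terms. All conditional distributions here are discrete, and all the conditional entropies are at most $H(w_n)$.

We shall discard unlikely events with the following form of Fano's inequality.

\begin{lemma}\label{L:fano}
There is a non-decreasing function $\Psi$, depending only on $\mu$, with $\Psi(t)\to0$ as $t\to0$, for which the following holds. Let $Z$ and $\kappa$ be random variables, with $\kappa$ discrete given $Z$. Let $A$ be a function of $(g_1,\dots,g_n,Z)$ that coincides with a function of $(\kappa,Z)$ outside an event $D$. Then
\[
 H(A\mid Z)\le H(\kappa\mid Z)+\log2+n\Psi(\bbP(D)).
\]
\end{lemma}

\begin{proof}
Put $\Psi(t)=\inf_{M>0}\bigl(Mt+\bbE(-\log\mu(g_1)-M)^+\bigr)$. By Gibbs' inequality,
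\[
 \bbP(D)H(g_i\mid D)\le\bbE\bigl(-1_D\log\mu(g_i)\bigr)\le\Psi(\bbP(D)).
\]
Now condition on $1_D$, at a cost of at most $\log 2$. On $D$ use $g_1,\dots,g_n$ to determine $A$, and off $D$ use $\kappa$.
\end{proof}

\subsection{The space of boundaries}

For $Y\in\Bnd(\Gamma,\mu)$ we view $L^p(Y)$ as a subspace of $L^p(B,\nu)$, and denote by $E_Y$ the conditional expectation onto it. We give $\Bnd(\Gamma,\mu)$ the topology of strong convergence of the operators $E_Y$ on $L^2$, or equivalently on $L^1$.

Put $k_g=\dd g\nu/\dd\nu$. These functions span a dense subspace of $L^1(B)$, because the Poisson transform is injective. We have
\[
 \bbP(w_n=g\mid Y)=\mu^{*n}(g)\,E_Yk_g,\qquad nh_\mu(Y)=H(w_n)-H(w_n\mid Y).
\]
Let $\fix_g(Y)$ be the measure of the set of points of $Y$ fixed by $g$. The continuity of entropy in the next lemma goes back to \cite{BHO2}.

\begin{lemma}\label{L:polish}
The space $\Bnd(\Gamma,\mu)$ is Polish, $h_\mu$ is continuous on it, and each $\fix_g$ is upper semi-continuous.
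\end{lemma}

\begin{proof}
The orthogonal projections of $L^2(B)$ form a Polish space in the strong topology. A projection $E$ is a conditional expectation iff it is positive and fixes constants. Its range is invariant iff $EU_gE=U_gE$ for the bounded operators $U_gf=f\circ g$. These conditions are closed.

With $\varphi(t)=-t\log t$, we have $H(w_1\mid Y)=\sum_g\int\varphi(\mu(g)E_Yk_g)\dd\nu$. Each term is continuous in $Y$, and lies in $[0,\varphi(\mu(g))]$ by Jensen's inequality. So the sum is continuous.

Finally, $\fix_g(Y)$ is the infimum of $\sum_i\nu(A_i\cap g^{-1}A_i)$ over finite $Y$-measurable partitions $\{A_i\}$. If $Y_j\to Y$, each such partition is a limit of $Y_j$-measurable partitions.
\end{proof}

\begin{lemma}\label{L:criterion}
Suppose that $E_{Y_j}f\to f$ for every $f\in L^2(Y)$, and that $\limsup h_\mu(Y_j)\le h_\mu(Y)$. Then $Y_j\to Y$.
\end{lemma}

\begin{proof}
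Fix $n$ and $0<\epsilon<1$. Let $p_j$ and $p$ be the conditional laws of $w_n$ given $Y_j$ and given $Y$. Put $q_j=(1-\epsilon)E_{Y_j}p+\epsilon\mu^{*n}$. The expected relative entropy of $p_j$ with respect to $q_j$ is
\begin{equation}\label{e:KL}
 \bbE\bigl(-\log q_j(w_n)\bigr)-H(w_n\mid Y_j).
\end{equation}
By the first assumption, $q_j\to(1-\epsilon)p+\epsilon\mu^{*n}$ in probability. Since $q_j\ge\epsilon\mu^{*n}$, dominated convergence bounds the limit of the first term by $H(w_n\mid Y)-\log(1-\epsilon)$. By the second assumption, the upper limit of \eqref{e:KL} is then at most $-\log(1-\epsilon)$.

As $\epsilon$ is arbitrary, Pinsker's inequality gives $p_j(g)\to p(g)$ in $L^1$. As $n$ is arbitrary, $E_{Y_j}k_g\to E_Yk_g$ for all $g\in\Gamma$. The $k_g$ span a dense subspace, so $Y_j\to Y$.
\end{proof}

\subsection{Piecewise affine maps and Thompson's group}

A \emph{cell} is an interval $[k2^{-n},(k+1)2^{-n})$ with $k\in\bbZ$ and $n\ge0$. A \emph{dyadic set} is a non-empty finite union of cells. If $X$ is dyadic and $Q$ is finite, we regard $X\times Q$ as a dyadic set made of disjoint integer translates of $X$.

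Let $\Aff$ be the group of maps $x\mapsto2^kx+r$, with $k\in\bbZ$ and $r\in\bbZ[1/2]$. For a dyadic set $X$, let $\PA(X)$ be the group of bijections of $X$ that are given by elements of $\Aff$ on each of finitely many intervals $[x,y)$ partitioning $X$. These intervals are the \emph{pieces} of the map. Their endpoints may be arbitrary real numbers.

Let $V(X)<\PA(X)$ consist of the bijections that send the cells of some finite partition affinely onto cells. Any two dyadic sets can be cut into the same number of cells. So $V(X)$ is isomorphic to Thompson's group $V$, which is infinite, simple and finitely generated \cite{CFP}. For dyadic $A\subset X$ we view $V(A)$ as a subgroup of $V(X)$. We use three standard facts.

\begin{itemize}
\item[(V1)] A bijection between proper dyadic subsets of $X$, which sends the cells of a finite partition affinely onto cells, extends to an element of $V(X)$.
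\item[(V2)] If dyadic sets $A$ and $A'$ intersect, then $V(A)$ and $V(A')$ generate $V(A\cup A')$.
\item[(V3)] The permutation representation of $V(X)$ on $\ell^2(X)$, where $X$ is viewed as a discrete set, does not have almost invariant vectors.
\end{itemize}

For (V1), match the complements. For (V2), note that the transpositions of small cells generate a normal subgroup of $V(A\cup A')$, hence the whole group. Then write $(I\,I')=(I\,J)(J\,I')(I\,J)$ with $J\subset A\cap A'$. If (V3) failed, $X$ would carry an invariant finitely additive probability measure. By (V1) all proper dyadic subsets would have the same mass, which is absurd.

\section{Regularity and uniqueness of stationary measures}\label{S:stationary}

By an \emph{action} on a dyadic set $X=X_\rho$ we mean a homomorphism $\rho:\Gamma\to\PA(X)$. It is \emph{full} if $\rho(\Gamma)\supset V(X)$. We omit $\rho$ from the notation when it is fixed. This section is devoted to the following result.

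\begin{theorem}[Full actions are boundaries]\label{T:boundary}
A full action $\rho$ on $X$ has a unique stationary measure $\nu_\rho$. This measure has no atoms and is positive on every cell of $X$. The space $B_\rho=(X,\nu_\rho)$ is a $\mu$-boundary, and for $z$ of law $\nu_\rho$, independent of the walk,
\begin{equation}\label{e:orbit}
 h_\mu(B_\rho)=\lim_{n\to\infty}\frac1nH(w_nz\mid z).
\end{equation}
\end{theorem}

Our maps are discontinuous, so we first have to prevent mass from accumulating at a point. Call a collection of actions \emph{tame} if the following hold.
\begin{itemize}
\item[(T1)] The sets $X_\rho$ lie in one bounded interval. The maps $\rho(s)$, $s\in S$, have boundedly many pieces, on which they are given by elements of one finite subset of $\Aff$.
\item[(T2)] There is $c>0$ such that $\max_{s\in S}\|f\circ\rho(s)-f\|\ge c\|f\|$ for all $\rho$ in the collection and all $f\in\ell^2(X_\rho)$.
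\end{itemize}
Neither condition depends on $S$, and it is enough to check (T2) with any fixed finite subset of $\Gamma$ in place of $S$. By (V3), a single full action is tame.

\begin{lemma}\label{L:regularity}
Every action in a tame collection has a stationary measure. For every $\epsilon>0$ there is $\delta>0$ such that all stationary measures of all these actions give mass at most $\epsilon$ to intervals of length at most $\delta$.
\end{lemma}

\begin{proof}
Let $\bar\mu$ be a finite convex combination of convolution powers of $\mu$ whose support contains $S\cup\{e\}$. By (T2), its averaging operator on $\ell^2(X_\rho)$ has norm at most some $\theta\in(0,1)$, independent of $\rho$. So the atoms of $\bar\mu^{*n}*\delta_x$ have mass at most $\theta^n$.

Fix $R\ge1$. By (T1), the affine maps occurring in the $\rho(g)$ with $|g|\le2R$ belong to a finite set $\mathcal A_R$ independent of $\rho$. They have at most $CR$ different slopes. Thus at most $CR$ of them fix a given point $y\in\bbR$. Choose an open interval $I_y\ni y$ that is disjoint from its images under all the others.

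If $gx$ and $g'x$ lie in $I_y$ and $|g|,|g'|\le R$, then $g'x$ is the image of $gx$ under a member of $\mathcal A_R$ fixing $y$. So $I_y$ contains at most $CR$ such points, and
\[
 \bar\mu^{*n}*\delta_x(I_y)\le CR\,\theta^n+\bar\mu^{*n}\{g:|g|>R\}.
\]
Take $R=\lceil\theta^{-n/2}\rceil$. Since $\bar\mu$ has a finite logarithmic moment, the right side is less than $\epsilon$ for some $n$. By compactness there is $\delta>0$ such that every interval of length at most $\delta$ meeting some $X_\rho$ lies in some $I_y$. This proves the second assertion, because a stationary measure satisfies $\eta=\bar\mu^{*n}*\eta$.

For existence, let $\eta_N=\frac1N\sum_{i<N}\mu^{*i}*\delta_x$. For each $n$ we have $\|\bar\mu^{*n}*\eta_N-\eta_N\|\to0$, so the same estimate shows that any weak limit of $\eta_N$ has no atoms. Each $\rho(g)$ is continuous off a finite set, and therefore this limit is stationary.
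\end{proof}

We say that actions $\rho_j$ \emph{converge} to an action $\rho$ if $\{\rho_j\}$ is tame, $X_\rho\subset X_{\rho_j}$, and for each $g\in S$ the Lebesgue measure of
\[
 \Delta_j(g)=X_{\rho_j}\setminus\{x\in X_\rho:\rho_j(g)x=\rho(g)x\}
\]
tends to zero.

\begin{lemma}\label{L:limit}
Let $\rho_j\to\rho$, and let $\nu_j$ be stationary for $\rho_j$. Then $\nu_j(\Delta_j(g))\to0$ for every $g\in\Gamma$. Every weak limit point of $(\nu_j)$ is a non-atomic stationary measure for $\rho$.
\end{lemma}

\begin{proof}
For $g\in S$, the set $\Delta_j(g)$ is a union of boundedly many intervals, so Lemma~\ref{L:regularity} applies. The general case follows from \eqref{e:harnack} and the inclusion $\Delta_j(sg)\subset\Delta_j(g)\cup\rho_j(g)^{-1}\Delta_j(s)$. Limit points have no atoms by Lemma~\ref{L:regularity}. We may therefore pass to the limit in the stationarity equation, after replacing $\rho_j(g)$ by $\rho(g)$.
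\end{proof}

Now fix a full action on $X$. For each $g\in\Gamma$ there is a set $Z_g\subset X$ of at most $C|g|$ points such that \emph{every cell in $X\setminus Z_g$ is mapped by $g$ affinely onto a cell}. For $s\in S$, take the left endpoints of the pieces, together with $X\cap2^{-N}\bbZ$ for a large $N$. For a shortest word $g=s_k\cdots s_1$, take the union of the sets $(s_{i-1}\cdots s_1)^{-1}Z_{s_i}$.

By the last two lemmas, the stationary measures form a non-empty compact convex set. Let $\lambda$ be an extreme point. It is ergodic and has no atoms. By fullness it is positive on cells and is not invariant, so $h_\mu(\lambda)>0$.

The next lemma derives contraction from positive entropy. The method is the one used by Malicet \cite{Malicet} for circle homeomorphisms; see \cite{MM} for Cantor sets. Here we must also avoid the discontinuities.

\begin{lemma}\label{L:contraction}
Let $z$ have law $\lambda$ and be independent of $\omega$. Almost surely there is a cell $I\ni z$ that each $g_n\cdots g_1$ maps affinely onto a cell $I_n$, with $\diam I_n\to0$.
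\end{lemma}

\begin{proof}
For $0<\delta\le1$ put
\[
 r_\delta(g,x)=\sup\Bigl\{\frac{\lambda(gI)}{\lambda(I)}:\ I\subset X\text{ a cell},\ x\in I,\ \lambda(I)\le\delta\Bigr\}.
\]
The martingale maximal inequality gives $\lambda\{r_1(g,\cdot)>t\}\le1/t$, so $\int\log^+r_1(g,x)\dd\lambda(x)\le1$. As $\delta\to0$, the function $r_\delta(g,\cdot)$ decreases a.e.\ to $\dd g^{-1}\lambda/\dd\lambda$. Since $h_\mu(\lambda)>0$, we can choose $\delta$ and $c>0$ with $\iint\log r_\delta\dd\lambda\dd\mu<-c$.

Let $z_n=g_n\cdots g_1z$. The process $(g_{n+1},z_n)$ is stationary and ergodic, with marginal $\mu\times\lambda$. So almost surely there is a finite $M\ge1$ such that
\[
 \prod_{i<n}r_\delta(g_{i+1},z_i)\le Me^{-cn}\qquad(n\ge0).
\]
Call $n$ \emph{bad} if $z_n$ lies in a cell of $\lambda$-measure at most $e^{-cn}$ that meets $Z_{g_{n+1}}$. The cells containing a given point are nested. Hence
\[
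 \sum_n\bbP(n\text{ is bad})\le\sum_n\bbE\min\bigl(1,C|g_1|e^{-cn}\bigr)<\infty,
\]
by the logarithmic moment assumption. So there is a random $n_0$ such that no $n\ge n_0$ is bad. Also, almost surely $z_n\notin Z_{g_{n+1}}$ for all $n$.

Choose a cell $I\ni z$ so small that $M\lambda(I)\le\delta$, and that $I_n=g_n\cdots g_1I$ misses $Z_{g_{n+1}}$ for $n<n_0$. We claim that each $I_n$ is a cell with
\[
 \lambda(I_n)\le\lambda(I)\prod_{i<n}r_\delta(g_{i+1},z_i)\le\delta e^{-cn}.
\]
Indeed, if this holds for $n$, then $I_n$ misses $Z_{g_{n+1}}$. So $g_{n+1}$ maps it affinely onto a cell, whose measure is at most $r_\delta(g_{n+1},z_n)\lambda(I_n)$. This proves the claim. Since $\lambda$ is positive on cells, $\diam I_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:boundary}]
Let $\eta$ be any stationary measure. By martingale convergence, the weak limit $\eta_\omega=\lim w_n\eta$ exists almost surely on the closure of $X$. Moreover, $w_n\gamma\eta\to\eta_\omega$ for every $\gamma\in\Gamma$. This is the lemma of Guivarc'h and Raugi \cite{GR}. It requires no continuity, since it follows from $\sum_n\bbE|f(w_{n+k})-f(w_n)|^2<\infty$ for bounded harmonic functions $f$.

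By Lemma~\ref{L:contraction} there is a cell $J$ such that $\diam(g_n\cdots g_1J)\to0$ with probability $p_0>0$. Fix $\epsilon>0$. By (V1) there is $\gamma\in\Gamma$ with $\gamma\eta(J)>1-\epsilon$. Since $w_n$ has the law of $g_n\cdots g_1$, with probability at least $p_0$ we have $\diam(w_nJ)<\epsilon$ for infinitely many $n$. On that event, $\eta_\omega$ gives mass at least $1-\epsilon$ to a closed interval of length $\epsilon$. Letting $\epsilon\to0$, we find that $\eta_\omega$ is a point mass with probability at least $p_0$.

The average of $\eta_\omega$ is the non-atomic measure $\eta$. So almost surely $\eta_\omega$ charges no endpoint of a piece of any $\rho(g)$, and therefore $\eta_\omega=g_1\eta_{T\omega}$. By ergodicity of $T$, the measure $\eta_\omega$ is almost surely a point mass. Thus $(X,\eta)$ is a $\mu$-boundary. Applying this to the average of two stationary measures shows that they are equal. So $\nu_\rho=\lambda$.

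By \eqref{e:entropy}, it remains to prove that $H(z\mid z_n)=o(n)$, where $z_n=g_n\cdots g_1z$. Given $\epsilon>0$, choose $k$ such that, with probability greater than $1-\epsilon$, Lemma~\ref{L:contraction} holds for the cell $I\ni z$ of length $2^{-k}$. Let $D$ be the event that this fails or that $|g_n\cdots g_1|>R_n$.

Off $D$, let $\kappa$ record $I$ and the slope of $g_n\cdots g_1$ on it. On $D$, let $\kappa$ be constant. Then $\kappa$ takes $O(2^kR_n)$ values. Off $D$, the pair $(\kappa,z_n)$ determines the cell $I_n$, hence the affine map $I\to I_n$, hence $z$. Lemma~\ref{L:fano} and \eqref{e:Rn} give $\limsup\frac1nH(z\mid z_n)\le\Psi(2\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\section{Continuity of boundaries and of entropy}\label{S:continuity}

We now show that $B_\rho$ depends continuously on $\rho$. It is important that the statement allows a finite extension, which the limiting boundary does not see.

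\begin{theorem}[Continuity]\label{T:continuity}
Let $\rho$ be a full action on $X$, and let $Q$ be a finite $\Gamma$-set. If full actions $\rho_j$ converge to the diagonal action on $X\times Q$, then $B_{\rho_j}\to B_\rho$ in $\Bnd(\Gamma,\mu)$.
\end{theorem}

\begin{proof}
We verify the two assumptions of Lemma~\ref{L:criterion}. Let $\pr:X_{\rho_j}\to X$ be the projection on $X\times Q$, extended by a constant. Put $\eta_j=\pr_*\nu_{\rho_j}$. By Lemma~\ref{L:limit} and uniqueness of $\nu_\rho$, we have $\eta_j\to\nu_\rho$ weakly.

Let $x_j(\omega)$ and $x(\omega)$ be the limit points of the walk in $B_{\rho_j}$ and in $B_\rho$, and put $y_j=\pr\circ x_j$. Fix $n$. By Lemma~\ref{L:limit}, $y_j(\omega)=\rho(w_n)y_j(T^n\omega)$ with probability tending to $1$. Here $y_j(T^n\omega)$ has law $\eta_j$ and is independent of $w_n$. For $f$ continuous on $\bbR$, let $m_n=\int f\circ\rho(w_n)\dd\nu_\rho$. Then
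\[
 \lim_j\bbE|f(y_j)-m_n|=\bbE\int|f(\rho(w_n)y)-m_n|\dd\nu_\rho(y)=\bbE|f(x)-m_n|.
\]
The right side tends to $0$ as $n\to\infty$. So $f(y_j)\to f(x)$ in $L^1$, and by boundedness in $L^2$. The functions $f(x)$ are dense in $L^2(B_\rho)$, and $f(y_j)\in L^2(B_{\rho_j})$. This gives the first assumption.

For the second, let $\Phi_n(y)=H(\rho(w_n)y)$ for $y\in X$. The partition of a finite subset of $\Gamma$ according to the value of $\rho(g)y$ is locally constant in $y$ off a finite set. Since $H(w_n)<\infty$, the function $\Phi_n$ is a uniform limit of functions of such partitions. So it is bounded, and continuous off a countable set.

Let $z$ have law $\nu_{\rho_j}$. Outside the event $z\in\Delta_j(w_n)$, the point $\rho_j(w_n)z$ is determined by $\rho(w_n)\pr(z)$ and an element of $Q$. By \eqref{e:entropy} and Lemmas~\ref{L:fano} and~\ref{L:limit},
\[
 \limsup_j\,nh_\mu(B_{\rho_j})\le\lim_j\int\Phi_n\dd\eta_j+\log(2|Q|)
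 =\int\Phi_n\dd\nu_\rho+\log(2|Q|).
\]
Divide by $n$ and use \eqref{e:orbit}.
\end{proof}

\subsection{Families of actions}

Let $\Gamma$ be as in Theorem~\ref{T:main}. A \emph{standard pair} $(a,b)$ consists of two members of a free basis if $\Gamma$ is free. For a surface group, it consists of the generators $a_1,b_1$ of a presentation with the single relator $\prod_i[a_i,b_i]$, where $[a,b]=aba^{-1}b^{-1}$. Standard pairs have two properties.
\begin{itemize}
\item[(P1)] Any two permutations of a set are the images of $a$ and $b$ under some action of $\Gamma$.
\item[(P2)] If $\tau$ commutes with $\rho(a)$, then replacing $\rho(b)$ by $\rho(b)\tau$, and keeping the other generators, defines an action of $\Gamma$.
\end{itemize}
Both are clear for free groups. For surface groups, (P1) is obtained by sending $(a_2,b_2)$ to the images of $(b,a)$, and any further generators to the identity. Property (P2) holds because the commutator $[\rho(a),\rho(b)]$ does not change.

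Fix a standard pair. A \emph{family} is a collection $\rho=(\rho_u)_{u\in[0,1]}$ of actions on one dyadic set $X$ such that
\begin{itemize}
\item (T1) holds;
\item for $s\in S$, the Lebesgue measure of $\{x:\rho_{u'}(s)x\ne\rho_u(s)x\}$ tends to $0$ as $u'\to u$;
\item $\rho_u(a)$ does not depend on $u$, and is an element of finite order in $V(X)$.
\end{itemize}
We say that $\gamma\in\Gamma$ \emph{represents} $v\in V(X)$ if $\rho_u(\gamma)=v$ for all $u$. The represented elements form a subgroup $G(\rho)$ of $V(X)$. The family is \emph{full} if $G(\rho)=V(X)$.

A full family is tame, by (V3). So Theorem~\ref{T:continuity}, with $Q$ a point, shows that $u\mapsto B_{\rho_u}$ is a continuous path in $\Bnd(\Gamma,\mu)$.

\begin{remark}\label{R:finite}
Let $Q$ be a finite $\Gamma$-set. If a subgroup of $G(\rho)$ is isomorphic to $V$, then its elements can be represented by elements of $\Gamma$ acting trivially on $Q$. This is because $V$ has no proper subgroups of finite index.
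\end{remark}

The following theorem supplies full families. Its proof is postponed to Section~\ref{S:perturbation}.

\begin{theorem}[Perturbation]\label{T:perturbation}
Let $Q$ be a finite set of even size, and let $\rho$ be a family on $X\times Q$. Assume that $G(\rho)$ contains $v\times\id$ for all $v\in V(X)$. Assume also that $\rho_u(a)=\alpha\times\bar\alpha$, where $\alpha\in V(X)$ and $\bar\alpha$ is a permutation of $Q$.

Then for every sufficiently large prime $p$ there are full families $\rho^j$ such that the order of $\rho^j_u(a)$ is divisible by $p$, and $\rho^j_{u_j}\to\rho_u$ whenever $u_j\to u$.
\end{theorem}

\section{Estimating the range of entropy}\label{S:range}

\begin{theorem}[Range of entropy]\label{T:range}
Let $\Gamma$ be as in Theorem~\ref{T:main}, and let $\epsilon>0$. For some standard pair there is a full family $\rho$ with
\[
 h_\mu(B_{\rho_0})<\epsilon,\qquad h_\mu(B_{\rho_1})>\hRW(\Gamma,\mu)-\epsilon.
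\]
\end{theorem}

We first pass to a free quotient. Louder and Magee \cite[Proposition~1.7]{LM} proved the following. For every limit group there are constants $C,D$ such that, for each $R$, some epimorphism onto a free group is injective on the ball of radius $R$, and maps it into the ball of radius $CR^D$ with respect to some basis. Surface groups are limit groups \cite{Baumslag}.

\begin{lemma}\label{L:quotient}
Let $\Gamma$ be a non-abelian limit group. There are integers $R_n'$ with $\log R_n'=o(n)$ such that, for all large $n$, the following holds. Some epimorphism $\phi$ onto a free group $F$ with basis $s_1,\dots,s_r$, where $2\le r\le|S|$, embeds the ball of radius $R_n$ into the ball of radius $R'_n$.

If $\Gamma$ is as in Theorem~\ref{T:main}, we may assume that $\phi(a)\in\{e,s_1\}$ for some standard pair $(a,b)$.
\end{lemma}

\begin{proof}
The first assertion follows from the quoted result and \eqref{e:Rn}. The image is non-abelian once the ball contains a non-trivial commutator.

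If $\Gamma$ is free, take $\phi=\id$. For a surface group, realize $\phi$ by a map from the surface to a wedge of circles, transverse to an interior point of one circle. The preimage of this point is a multicurve, dual to a non-zero cohomology class. So one of its components is a non-separating simple closed curve, and this curve lies in the kernel of $\phi$. Every non-separating simple closed curve is freely homotopic to $a_1$ for some standard presentation.
\end{proof}

Let $L=\langle s_1,\dots,s_r\mid s_1^m,\dots,s_r^m\rangle$. Its elements are reduced words in the \emph{syllables} $s_i^k$, $0<k<m$. It acts on the compact space $\partial L$ of infinite reduced words. The next lemma is an entropy version of Haagerup's inequality \cite{Haagerup}. The original inequality is combined with polynomial distortion in the same way in \cite{LM}.

\begin{lemma}\label{L:haagerup}
Let $w\in L$ and $\xi\in\partial L$ be independent, and suppose that $w$ has at most $R$ syllables. Then $w$ is a function of $(\kappa,w\xi)$ for some random variable $\kappa$ with
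\[
 H(\kappa)\le3\log(R+1)+\log(rm).
\]
\end{lemma}

\begin{proof}
Write $w=w'cw''$. Here $w''$ is the longest terminal string of syllables that cancels completely against $\xi$, and $c$ is the preceding syllable, or $e$ if there is none. Let $\ell'$ and $\ell''$ be the numbers of syllables of $w'$ and $w''$. Since $w'$ is a prefix of $w\xi$, we can take $\kappa=(\ell',c,w'')$.

The word $w''$ is a function of $(w,\ell'')$, and also of $(\xi,\ell'')$. So, in terms of mutual information,
\[
 H(w''\mid\ell'')\le I(w;\xi\mid\ell'')\le I(w;\xi)+H(\ell'')=H(\ell'').
\]
Thus $H(\kappa)\le H(\ell')+H(c)+2H(\ell'')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:range}]
Choose $\delta>0$ with $\Psi(2\delta)<\epsilon/2$. Apply Lemma~\ref{L:quotient} and put $m=2R_n'+1$. We fix $n$ so large that
\begin{equation}\label{e:choice}
 \bbP(|w_n|>R_n)<\delta,\qquad 3\log(R_n'+1)+\log(2rm)<n\epsilon/2.
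\end{equation}
The composition $\bar\phi:\Gamma\to F\to L$ is still injective on the ball of radius $R_n$.

\medskip
\emph{Step 1: deforming a ping-pong action.}
Partition $X=[0,1)$ into cells $U_{i,k}$, where $1\le i\le r$ and $0<k<m$. Put $U_{i,0}=X\setminus\bigcup_{k\ne0}U_{i,k}$. Choose $\alpha_i\in V(X)$ of order $m$ with $\alpha_iU_{i,k}=U_{i,k+1}$ for all $k\in\bbZ/m$. The recursion
\[
 \xi(x)=s_i^k\,\xi(\alpha_i^{-k}x)\qquad(x\in U_{i,k},\ k\ne0)
\]
defines a Borel map $\xi:X\to\partial L$ with $\xi(\alpha_ix)=s_i\xi(x)$.

For $u\in[0,1]$, take the initial subinterval of $U_{i,1}$ of relative length $u$. Let $\alpha_{i,u}$ agree with $\alpha_i$ on the $\alpha_i$-orbit of this subinterval, and be the identity elsewhere. Then $\alpha_{i,u}^m=\id$, $\alpha_{i,0}=\id$ and $\alpha_{i,1}=\alpha_i$. Define a family $\rho^\circ$ on $X\times\bbZ/N$, factoring through $\phi$, by
\[
 s_1(x,q)=(\alpha_1x,q+1),\qquad s_i(x,q)=(\alpha_{i,u}x,q)\quad(i\ge2).
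\]
The even number $N$ will be chosen below.

\medskip
\emph{Step 2: making the family full.}
The group $V(X)$ has generators $\beta_1,\dots,\beta_d$ of distinct prime orders greater than $m$. Indeed, it is generated by finitely many conjugates of a $3$-cycle of cells that do not cover $X$. For any primes $p,p'$, such a $3$-cycle is the commutator of a $p$-cycle and a $p'$-cycle of cells with exactly one cell in common.

Let $N>dm$. Define $\rho^\bullet$ like $\rho^\circ$, except that $s_2$ acts by $\beta_l$ on the fibre $X\times\{lm\}$, for $1\le l\le d$. By the Chinese Remainder Theorem, some power of $s_2$ acts by $\beta_l$ on that fibre and trivially elsewhere, for all $u$. Since $s_1^m$ only shifts the fibres, $G(\rho^\bullet)$ contains $V(X\times\{0\})$. Conjugating by powers of $s_1$, we see that it contains every $V(X\times\{q\})$.

As $\phi(a)\in\{e,s_1\}$, Theorem~\ref{T:perturbation} applies to $\rho^\bullet$ and gives full families $\rho^j$. Let $u\in\{0,1\}$, and let $z$ have the stationary law of $\rho^j_u$ and be independent of the walk. The only stationary measure on $\bbZ/N$ is uniform. So, by Lemma~\ref{L:limit}, the probability that $z$ lies in a given fibre tends to $1/N$. The maps $\rho_u^\bullet(g)$ and $\rho_u^\circ(g)$ differ on at most $d|\phi(g)|$ fibres. Hence
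\[
 \limsup_j\,\bbP\bigl(z\notin X\times\bbZ/N\ \text{ or }\ \rho^j_u(w_n)z\ne\rho^\circ_u(w_n)z\bigr)
 \le\bbE\min\Bigl(1,\frac{d|\phi(w_n)|}N\Bigr).
\]
Fix $N$, and then $j$, so that this probability is less than $\delta$ for $u=0$ and $u=1$. Put $\rho=\rho^j$. Let $D$ be the union of the displayed event and $\{|w_n|>R_n\}$. Then $\bbP(D)<2\delta$.

\medskip
\emph{Step 3: the two endpoints.}
Let $u=0$. Off $D$ we have $\rho_0(w_n)z=s_1^\kappa z$, where $s_1$ acts as in Step 1 and $\kappa$ is the exponent sum of $s_1$ in $\phi(w_n)$. Put $\kappa=0$ on $D$. Then $\kappa$ takes at most $m$ values. By \eqref{e:entropy}, Lemma~\ref{L:fano} and \eqref{e:choice},
\[
 nh_\mu(B_{\rho_0})\le H(\rho_0(w_n)z\mid z)\le\log(2m)+n\Psi(2\delta)<n\epsilon.
\]

Let $u=1$. Extend $\xi$ to $X_{\rho_1}$ through the first coordinate on $X\times\bbZ/N$, and by a constant elsewhere. Put $w=\bar\phi(w_n)$ if $|w_n|\le R_n$, and $w=e$ otherwise. Apply Lemma~\ref{L:haagerup} to $w$ and $\xi(z)$. Off $D$ we have $w\xi(z)=\xi(\rho_1(w_n)z)$, and $w$ determines $w_n$. So Lemma~\ref{L:fano} and \eqref{e:choice} give
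\[
 H(w_n\mid\rho_1(w_n)z)<n\epsilon.
\]
Since $H(w_n)\ge n\hRW(\Gamma,\mu)$, formula \eqref{e:entropy} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection{A criterion for minimality}

We need a form of minimality that passes to generic limits. Write $\osc f=\operatorname{ess\,sup}f-\operatorname{ess\,inf}f$. Say that a $\mu$-boundary $Y$ has \emph{property} $(*)$ if
\begin{equation}\tag{$*$}
 \sup_{\gamma\in\Gamma}\int(f\circ\gamma)\,\psi\dd\nu\ \ge\ \tfrac12\,\|\psi\|_1\osc f
 \qquad\bigl(f\in L^\infty(Y),\ \psi\in L^1_0(Y)\bigr).
\end{equation}
This plays the role that density in a Lie group plays in \cite{DF}.

Property $(*)$ implies that a non-constant $f$ cannot annihilate the orbit of a non-zero $\psi$. By the Hahn--Banach theorem, $L^1_0(Y)$ then has no non-zero proper closed invariant subspace. For a quotient $Y'$ of $Y$, the annihilator of $L^\infty(Y')$ is a closed invariant subspace of $L^1_0(Y)$. So $Y'$ is either $Y$ or a point.

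\begin{prop}\label{P:star}
If $\rho$ is a full action, then $B_\rho$ has property $(*)$.
\end{prop}

\begin{proof}
We may assume that $f$ has essential infimum $0$ and essential supremum $1$. The integral of $\psi$ over $\{\psi>0\}$ is $\frac12\|\psi\|_1$. So it suffices to approximate every indicator function $1_A$ in $L^1(\nu_\rho)$ by functions $f\circ v$ with $v\in V(X)$. We may assume that $A$ is dyadic.

Fix a small $\epsilon>0$. Along almost every path of the walk, with limit point $x$, we have $w_n\nu_\rho\to\delta_x$ and $\int f\circ w_n\dd\nu_\rho\to f(x)$. Choose two such paths with irrational limits $x,x'$ satisfying $f(x)>1-\epsilon$ and $f(x')<\epsilon$. Choose disjoint cells $J\ni x$ and $J'\ni x'$ that do not cover $X$. Far along the two paths we find $g,g'\in\Gamma$ with
\[
 g\nu_\rho(J)>1-\epsilon,\quad \|f\circ g-1\|_1<\epsilon,\qquad
 g'\nu_\rho(J')>1-\epsilon,\quad \|f\circ g'\|_1<\epsilon.
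\]
Since $\nu_\rho$ has no atoms, there are finite unions of cells
\[
 A_1\subset(A\cap g^{-1}J)\setminus Z_g,\qquad A_2\subset(g'^{-1}J'\setminus A)\setminus Z_{g'}
\]
with $1-3\epsilon<\nu_\rho(A_1\cup A_2)<1$. By (V1), some $v\in V(X)$ agrees with $g$ on $A_1$ and with $g'$ on $A_2$. Then $\|f\circ v-1_A\|_1<5\epsilon$.
\end{proof}

\begin{prop}\label{P:Gdelta}
Property $(*)$ defines a $G_\delta$ subset of $\Bnd(\Gamma,\mu)$.
\end{prop}

\begin{proof}
Let $K=\{f\in L^\infty(B):0\le f\le1\}$, with its compact weak-* topology. For $\psi\in L^1(B)$, the function
\[
 (Y,f)\mapsto\int(E_Yf)\,\psi\dd\nu=\int f\,E_Y\psi\dd\nu
\]
is jointly continuous on $\Bnd(\Gamma,\mu)\times K$.

Fix $\psi\in L^1_0(B)$, $g,g'\in\Gamma$ and $\epsilon>0$. Consider the set of $Y$ such that for every $f\in K$ there is $\gamma\in\Gamma$ with
\[
 \int\bigl((E_Yf)\circ\gamma\bigr)\psi\dd\nu>\tfrac12\|E_Y\psi\|_1\int(E_Yf)(k_g-k_{g'})\dd\nu-\epsilon.
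\]
For fixed $\gamma$, both sides are jointly continuous in $(Y,f)$. Since $K$ is compact, this set of $Y$ is open.

The left side is unchanged when $\psi$ is replaced by $E_Y\psi$. By martingale convergence, the supremum over $g,g'$ of the integral on the right is $\osc E_Yf$. So $(*)$ describes the intersection of these open sets over all $g,g'$, all rational $\epsilon>0$, and all $\psi$ in a countable dense subset of $L^1_0(B)$.
\end{proof}

\subsection{Generic paths of boundaries}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $\epsilon>0$ with $\epsilon<t<\hRW(\Gamma,\mu)-\epsilon$, and fix the standard pair given by Theorem~\ref{T:range}. The space of continuous paths $c:[0,1]\to\Bnd(\Gamma,\mu)$ is Polish under uniform convergence. Let $\mathcal P$ be the closure in it of the set of paths $u\mapsto B_{\rho_u}$ given by full families.

Let $\rho$ be a full family, and let $Q$ be a finite $\Gamma$-set of even size. By Remark~\ref{R:finite}, the diagonal family on $X\times Q$ satisfies the assumptions of Theorem~\ref{T:perturbation}. Let $\rho^j$ be the resulting full families. By Theorem~\ref{T:continuity}, $B_{\rho^j_{u_j}}\to B_{\rho_u}$ whenever $u_j\to u$. Hence \emph{the paths of $\rho^j$ converge uniformly to the path of $\rho$}.

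We claim that the following sets are comeager.

\medskip
\emph{(1) The paths in $\mathcal P$ all of whose points have property $(*)$.}
The paths contained in a given open set form an open set. So this set is a $G_\delta$ by Proposition~\ref{P:Gdelta}. It is dense by Proposition~\ref{P:star}.

\medskip
\emph{(2) The paths in $\mathcal P$ all of whose points are essentially free.}
Fix $g\ne e$ and $\delta>0$. By Lemma~\ref{L:polish}, the set of $c\in\mathcal P$ with $\fix_g(c(u))<\delta$ for all $u$ is open. It suffices to show that it is dense.

The group $\Gamma$ is residually finite, so $g$ acts without fixed points on some finite $\Gamma$-set $Q$. Taking two copies, we may assume that $|Q|$ is even. Approximate a given full family as above, using this $Q$. Along any convergent sequence $u_j$, the fixed points of $\rho^j_{u_j}(g)$ lie in the set $\Delta_j(g)$ of Lemma~\ref{L:limit}. Their stationary measure therefore tends to $0$. By compactness of $[0,1]$, we get $\sup_u\fix_g(B_{\rho^j_u})\to0$.

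\medskip
\emph{(3) The pairs in $\mathcal P\times\mathcal P$ with disjoint images.}
This set is open. Take two full families, and let $M$ be the order of $a$ in the first. Approximate the second as above, using a prime $p>M$. Then $a^M$ acts trivially on all boundaries of the first path. On the boundaries of the approximating paths it acts by a non-trivial element of Thompson's group, and so moves a set of positive measure. Hence the images are disjoint, and the set is dense.

\medskip
By (3), $\mathcal P$ has no isolated points. By Theorem~\ref{T:range} and Lemma~\ref{L:polish}, the set
\[
 \mathcal U=\bigl\{c\in\mathcal P:\ h_\mu(c(0))<t<h_\mu(c(1))\bigr\}
\]
is open and non-empty. Mycielski's theorem \cite[Theorem~19.1]{Kechris} states that, given a comeager binary relation on a non-empty perfect Polish space, there is a Cantor set in which any two distinct points are related. So $\mathcal U$ contains continuum many paths that satisfy (1) and (2) and have pairwise disjoint images.

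Entropy is continuous along each of these paths, so each contains a boundary of entropy $t$. These boundaries are distinct and essentially free, and they have property $(*)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:limit}]
Given $\epsilon>0$, choose $n$, $\phi$ and $L$ as in \eqref{e:choice}. Let $\eta$ be a stationary measure for the action of $\Gamma$ on the compact space $\partial L$, and let $\xi$ have law $\eta$. As in Step 3 of Section~\ref{S:range}, Lemmas~\ref{L:haagerup} and~\ref{L:fano} give $H(w_n\mid w_n\xi)<n\epsilon$. This action factors through $F$, so
\[
 \hRW(F,\phi_*\mu)\ge h_\mu(\partial L,\eta)>\hRW(\Gamma,\mu)-\epsilon.
\]
Now apply Theorem~\ref{T:main} to $(F,\phi_*\mu)$. Its boundaries are $\mu$-boundaries of $\Gamma$, with the same entropies and the same quotients.
\end{proof}

\section{Perturbation to full families}\label{S:perturbation}

It remains to prove Theorem~\ref{T:perturbation}. We adjoin to $X\times Q$ finitely many copies of a small cell, and connect them to $X\times Q$ using (P2). We isolate part of a generator by giving it an order prime to that of the rest. This device is familiar from the study of generators of full groups; compare \cite{LeMaitre}.

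\subsection{The construction}

Let $M$ be the order of $\rho_u(a)$. Choose an irrational point of $X$, and let $m$ be its period under $\alpha$. No non-trivial element of $\Aff$ fixes an irrational number. So every sufficiently small cell $I\subsetneq X$ containing this point has the following properties: the maps $\alpha^i$, $0\le i<m$, send $I$ affinely onto disjoint cells, and $\alpha^m$ is the identity on $I$.

Put $\Sigma_0=\bbZ/m\times Q$. We identify $I\times\Sigma_0$ with a subset of $X\times Q$ by
\[
 (x,(i,q))\mapsto(\alpha^ix,q).
\]
On this subset, $a$ acts through a permutation of $\Sigma_0$.

Let $p>\max(M,|\Sigma_0|)$ be prime. Let $\Sigma=P\cup P'$, where $P$ and $P'$ are sets of size $p$ with exactly one common point. Choose a copy $\Sigma_0'$ of $\Sigma_0$ inside $\Sigma\setminus P$. By (P1), there is an action of $\Gamma$ on $\Sigma$ in which
\begin{itemize}
\item $a$ is a $p$-cycle on $P$, acts on $\Sigma_0'$ as it does on $\Sigma_0$, and fixes the remaining points;
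\item $b$ maps $P$ onto $P'$.
\end{itemize}
Put
\[
 X_I=(X\times Q)\sqcup(I\times\Sigma)\ \subset\ X\times(Q\sqcup\Sigma).
\]
Let $\hat\rho_u$ act by $\rho_u$ on the first part, and through $\Sigma$ on the second.

We regard permutations of $\Sigma_0\sqcup\Sigma$ as elements of $V(X_I)$ that permute the copies of $I$. Let $\tau$ be the involution exchanging each point of $\Sigma_0$ with its copy in $\Sigma_0'$. It commutes with $\hat\rho_u(a)$. By (P2), we obtain a family $\rho^I$ by setting
\[
 \rho^I_u(b)=\hat\rho_u(b)\,\tau
\]
and keeping the other generators of $\hat\rho_u$. The order of $\rho^I_u(a)$ is $Mp$.

For $v\in V(X)$, let $\bar v$ act as $v\times\id$ on $X\times Q$, and trivially on $I\times\Sigma$.

\begin{lemma}\label{L:words}
The group $G(\rho^I)$ contains $\Alt(\Sigma_0\sqcup\Sigma)$ and all $\bar v$, $v\in V(X)$. Each of these is represented by an element of $\Gamma$ that does not depend on $I$.
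\end{lemma}

\begin{proof}
The element $a^M$ represents a $p$-cycle on $P$. Since $\tau$ commutes with $\hat\rho_u(a)$, the element $ba^Mb^{-1}$ represents a $p$-cycle on $P'$. These two cycles generate a transitive group on $\Sigma$. It is primitive, because $p$ is a prime greater than $|\Sigma|/2$. The commutator of the two cycles is a $3$-cycle. By Jordan's theorem, they generate $\Alt(\Sigma)$.

Let $\sigma$ be a product of $|\Sigma_0|$ disjoint transpositions exchanging $\Sigma_0'$ with a subset of $P$. Since $|Q|$ is even, $\sigma\in\Alt(\Sigma)$. The conjugate $\sigma'=\hat\rho_u(b)\sigma\hat\rho_u(b)^{-1}$ also lies in $\Alt(\Sigma)$, and does not depend on $u$. We have
\[
 \rho^I_u(b)^{-1}\sigma'\rho^I_u(b)=\tau\sigma\tau,\qquad \sigma(\tau\sigma\tau)\sigma=\tau.
\]
So $\tau$ is represented. The group $\Alt(\Sigma)$ and its conjugate by $\tau$ are alternating groups on overlapping sets. Together they generate $\Alt(\Sigma_0\sqcup\Sigma)$.

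By Remark~\ref{R:finite}, each $\bar v$ is represented for the family $\hat\rho$ by some word in the generators. In this word, replace $b$ by $b\gamma$, where $\gamma$ represents $\tau$. Since $\rho^I_u(b\gamma)=\hat\rho_u(b)$, the new word represents $\bar v$ for $\rho^I$. None of these choices involved $I$.
\end{proof}

\begin{lemma}\label{L:full}
The family $\rho^I$ is full.
\end{lemma}

\begin{proof}
Write $G=G(\rho^I)$, and fix $q\in Q$. Choose $\pi\in\Alt(\Sigma_0\sqcup\Sigma)$ that fixes $(0,q)$ and moves every other point $(0,q')$ into $\Sigma$.

Let $v,v'\in V(I)$. The elements $\bar v$ and $\pi\bar v'\pi^{-1}$ are supported on the copies of $I$, and preserve each copy. The only copy on which both can be non-trivial is $I\times\{q\}$. So their commutator acts as $[v,v']$ there, and trivially elsewhere. As $V$ is perfect, $V(I\times\{q\})\subset G$. Conjugating by all the $\bar v$, $v\in V(X)$, and using simplicity, we get $V(X\times\{q\})\subset G$.

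Let $y\in\Sigma$. Conjugate $V(X\times\{q\})$ by a $3$-cycle that sends $(0,q)$ to $y$ and has its third point in $\Sigma$. This gives
\[
 V\bigl(((X\setminus I)\times\{q\})\cup(I\times\{y\})\bigr)\subset G.
\]
As $q$ and $y$ vary, these sets and the fibres $X\times\{q\}$ cover $X_I$, and their intersection graph is connected. By (V2), $G=V(X_I)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:perturbation}}

We check that the collection of all $\rho_u^I$ is tame. Condition (T1) holds because $\tau$ and the maps on $I\times\Sigma$ have boundedly many pieces. These pieces are given by integer translations and by affine parts of powers of $\alpha$, none of which depend on $I$.

For (T2), fix a finite generating set of $V(X)$. Consider the corresponding elements $\bar v$, together with all of $\Alt(\Sigma_0\sqcup\Sigma)$. By Lemma~\ref{L:words}, they are represented by a finite subset of $\Gamma$ independent of $I$ and $u$.

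Suppose that each of them moves a unit vector $f\in\ell^2(X_I)$ by at most $\epsilon$. By (V3), the restriction of $f$ to $X\times Q$ has norm at most $C\epsilon$, where $C$ does not depend on $I$ or $u$. Each copy $I\times\{y\}$, $y\in\Sigma$, is carried into $X\times Q$ by an element of $\Alt(\Sigma_0\sqcup\Sigma)$. So the restriction of $f$ to that copy has norm at most $(C+1)\epsilon$. Hence
\[
 1\le(|\Sigma|+1)(C+1)\,\epsilon,
\]
which proves (T2).

Finally, let $I_j$ be cells shrinking to the chosen irrational point, and put $\rho^j=\rho^{I_j}$. These families are full by Lemma~\ref{L:full}. For $s\in S$, the maps $\rho^j_u(s)$ and $\rho_u(s)$ agree outside a set of Lebesgue measure $O(\diam I_j)$, uniformly in $u$. By the continuity of the family $\rho$, it follows that $\rho^j_{u_j}\to\rho_u$ whenever $u_j\to u$. \qed

\end{document}
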